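# On the cohomology of affine Deligne–Lusztig varieties of higher level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group over a non-archimedean local field, split over an unramified extension. We compute the part of a regular torus character in the cohomology of the affine Deligne–Lusztig variety $\dot X^m_x(b)$, for every level $m$, every $b$, and every $x$ far from the walls relative to $m$. It vanishes unless $b$ is $\sigma$-conjugate to $x$. In that case it lies in one explicit degree and is compactly induced, and for an elliptic torus it yields irreducible supercuspidal representations. We deduce Lusztig's expectation on semi-infinite Deligne–Lusztig varieties for every unramified elliptic torus and every Borel subgroup, with homology defined through affine Deligne–Lusztig varieties. There is no restriction on the residue field.

## 1. Introduction

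Deligne and Lusztig [DL76] attach a variety to a maximal torus $T$ of a finite reductive group and a Borel subgroup containing $T$. A character of $T$ in general position occurs in a single cohomology group. The resulting representation is irreducible and does not depend on the Borel subgroup.

Lusztig [Lus79] proposed the same construction over a local field $K$. For an unramified elliptic torus $T$ and a Borel subgroup $TU$ over $\breve K$, one obtains the *semi-infinite Deligne–Lusztig variety*
$$X^{(U)}=\{gU\in G(\breve K)/U(\breve K)\mid g^{-1}\sigma(g)\in U\cdot\sigma(U)\}.$$
He expected this set to have homology groups in which a regular character of $T(K)$ occurs in one degree and gives an irreducible supercuspidal representation.

Chan and Ivanov [CI21] obtained such homology groups for inner forms of $\mathrm{GL}_n$ by approximating $X^{(U)}$ with affine Deligne–Lusztig varieties of higher level. Takamatsu [Tak23] extended the approximation to $\mathrm{GSp}_{2n}$ and its inner form. Both papers assume that $U$ and $\sigma(U)$ are in Coxeter position. In that case $X^{(U)}$ is a disjoint union of translates of a variety attached to one parahoric subgroup [Iva21], [Nie23].

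Much is known about these parahoric varieties, especially for convex Borel subgroups; see [Nie24], [IN25], [Tky26], and, for all residue characteristics, [LNY26a], [LNY26b]. However, no such decomposition is available for a general Borel subgroup or a general affine Deligne–Lusztig variety. At Iwahori level one has the reduction method of He [He14]. At positive level, to our knowledge, the cohomology has been determined only for $\mathrm{GL}_2$ [Iva16] and for families of Coxeter type.

In rough terms, we prove the following.

1. The regular part of the cohomology of an affine Deligne–Lusztig variety of any level lies in one degree and occurs for one $\sigma$-conjugacy class. This holds for all elements far from the walls, with no Coxeter, minimality or convexity assumption.
2. Every $X^{(U)}$ is a limit of such varieties. The regular part of their homology stabilizes and behaves as Lusztig expected.
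3. For an arbitrary character, the alternating sum of the cohomology is independent of the level and of the Borel subgroup.

To be more precise, let $\mathbf a$ be the barycentre of a $\sigma$-stable alcove in the apartment of a maximal torus $T$. Put $\dot I^m=G(\breve K)_{\mathbf a,m+}$. For $x$ in the normalizer of $T$, put
$$\dot X^m_x(b)=\{g\dot I^m\mid g^{-1}b\sigma(g)\in \dot I^mx\dot I^m\},\qquad F=\mathrm{Ad}(x)\circ\sigma,\qquad \mu=F\mathbf a-\mathbf a.$$
The group $J_b(K)\times T(\mathcal O)^F$ acts on this variety. Let $\nu$ be the Newton vector of $x$, and let $\Psi$ be the set of roots with $\alpha(\mu)<0<(F\alpha)(\mu)$. For a character $\theta$ of $T(\mathcal O)^F$, let $r_\alpha$ be its depth along $\alpha^\vee$. We call $\theta$ *regular* if its stabilizer in the absolute Weyl group is trivial (see Subsection 2.3).

**Theorem 1.0.1** (see Theorem 2.3.1). *Suppose that $|\alpha(\mu)|>2m$ for all roots $\alpha$, and that $\theta$ is regular of depth at most $m$. Then $H^i_c(\dot X^m_x(b))_\theta\neq0$ if and only if $b$ is $\sigma$-conjugate to $x$ and*
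$$i=\ell(x)-\langle2\rho,\nu\rangle+\sum_{\alpha\in\Psi}(2m-r_\alpha).$$
*This group is compactly induced from an irreducible representation. If $T$ is elliptic in $J_x$, it becomes irreducible and supercuspidal once a central character is fixed.*

For $\mathrm{GL}_2$ this recovers the degree found in [Iva16]. We also prove a dimension formula at higher level (Proposition 5.1.1), which gives the next result. As in [CI21], we put $H_i(X)=H_c^{2\dim X-i}(X)$.

**Theorem 1.0.2** (see Theorem 5.2.1). *Let $T$ be any unramified elliptic maximal torus and $TU$ any Borel subgroup over $\breve K$. Then $X^{(U)}$ is the set-theoretic limit of affine Deligne–Lusztig varieties $\dot X^m_r$. For regular $\theta$ and $r\gg m\gg0$, the representation $H_i(\dot X^m_r)_\theta$ is independent of $r$ and $m$, and it is nonzero for exactly one $i$. It becomes irreducible and supercuspidal once a central character is fixed.*

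Statement (3) is Theorem 5.3.1.

Here the homology of $X^{(U)}$ means the stable value in Theorem 1.0.2. We do not construct transition morphisms between the $\dot X^m_r$, and we make no claim about the arc-sheaves of [Iva23]. The particular families in [CI21] and [Tak23] run along walls in higher rank, whereas ours approach $X^{(U)}$ from a generic direction.

We now sketch the proof. We write the cohomology as a $\sigma$-twisted orbital integral of a sheaf on the loop group. Such integrals are invariant under cyclic permutation of a convolution product. The character $\theta$ determines a hyperplane arrangement in the apartment, and each chamber $y$ gives a subgroup $J_y$ and an idempotent sheaf $e_y$.

The basic computation takes place in $\mathrm{SL}_2$. Let $\chi_\alpha$ be the local system attached to $\theta$ along $\alpha^\vee$, and suppose that it is nontrivial. Then the local system
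$$a\longmapsto\chi_\alpha(1-[ac]\varpi^{r_\alpha})$$
has no cohomology unless $c=0$. Hence crossing a wall is invertible, and $y$ can be moved freely.

The condition on $\mu$ lets us insert $e_y$ halfway between $\mathbf a$ and $F\mathbf a$. The key step, Proposition 4.1.1, shows that after a cyclic permutation the level subgroup can be removed at the cost of a shift. We then move $y$ to a position where Lang's theorem applies.

Several ingredients come from earlier work.

- The groups $J_y$ are variants of those of Roche [Roc98], whose sheaf theory was studied in [KS15]. For small $p$, the groups and their local systems appear in [LNY26a], [LNY26b].
- The supercuspidal representations that we find are those constructed in [LNY26b] (Remark 4.4.2). What is new is the determination of the cohomology of $\dot X^m_x(b)$.
- Cyclic permutation goes back to [DL76] and [He14]. For its sheaf-theoretic use in depth zero, see [Zhu25].
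- Subsection 3.4 uses the idea of covers [BK98]. Cleanness results related to Subsection 4.3 are proved in [BC24] and [Tky26].

Section 2 fixes the notation and states the main theorem. Section 3 develops the convolution calculus, and Section 4 proves the main theorem. Section 5 contains the applications.

## 2. Statement of the main theorem

### 2.1. Basic notation

Let $K$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$ and uniformizer $\varpi$. Let $\breve K$ be its completed maximal unramified extension, with valuation $\mathrm{ord}$, integers $\mathcal O\supset\mathfrak p$, Frobenius $\sigma$ and Teichmüller map $[\,\cdot\,]$.

All schemes are perfect schemes over $\overline{\mathbb F}_q$. The words "smooth" and "finite type" are understood up to perfection. Sheaves have coefficients in $\overline{\mathbb Q}_\ell$ with $\ell\ne p$, functors are derived, and Tate twists are ignored.

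Let $G$ be a connected reductive $K$-group and $T$ a maximal $K$-torus that splits over $\breve K$. We identify algebraic groups with their $\breve K$-points and with their loop groups. Let $N$, $W$, $\Phi$ and $\mathcal A$ be the normalizer, Weyl group, root system and reduced apartment of $T$.

Fix a Chevalley system $u_\alpha\colon\breve K\to U_\alpha$, defined over a finite unramified extension, such that
$$u_\alpha(a)u_{-\alpha}(c)=u_{-\alpha}\Big(\frac c{1+ac}\Big)\,\alpha^\vee(1+ac)\,u_\alpha\Big(\frac a{1+ac}\Big).\tag{2.1}$$
Put $U_{\alpha,n}=u_\alpha(\mathfrak p^n)$. For $z\in\mathcal A$ and $s\ge0$, the Moy–Prasad group $G_{z,s}$ is generated by $T_s$ and the $U_{\alpha,n}$ with $n+\alpha(z)\geq s$. We have $T_0=T(\mathcal O)=\mathsf T\times T_{0+}$, where $\mathsf T$ is the torus of Teichmüller elements.

### 2.2. Definition of the varieties

Fix $x\in N$ and put $F=\mathrm{Ad}(x)\circ\sigma$. It acts on $\Phi$ and, by an affine map, on $\mathcal A$. For sufficiently divisible $n$, the map $F^n$ is the translation by a vector $n\nu$. Put $\langle2\rho,\nu\rangle=\sum_{\alpha(\nu)>0}\alpha(\nu)$.

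For $b\in G$ put $J_b(K)=\{g\mid g^{-1}b\sigma(g)=b\}$. Let $M\supset T$ be the Levi subgroup whose roots are those vanishing on $\nu$. Then $J_x(K)=G^F=M^F$, because automorphisms of an isocrystal commute with its Newton cocharacter. We say that $T$ is *elliptic in $J_x$* if $X_*(T)^F$ is central in $M$.

Let $\mathbf a$ be a point of any open alcove of $\mathcal A$, let $m\geq0$ be an integer, and put $H=G_{\mathbf a,m+}$. Define
$$\dot X^m_{x,\mathbf a}(b)=\{gH\in G/H\mid g^{-1}b\sigma(g)\in Hx\,\sigma(H)\}.$$
For a $\sigma$-stable alcove this is the variety of the introduction. The general case is isomorphic to one of that form. Indeed, if $g_0$ carries a standard torus and $\sigma$-stable alcove to ours, replace $g$ by $gg_0$ and $x$ by $g_0^{-1}x\sigma(g_0)$.

These schemes are locally of finite type, and $J_b(K)$ has finitely many orbits on their irreducible components [HV20]. The same holds with any bounded closed set in place of the double coset. In particular, their compactly supported cohomology groups are finitely generated smooth representations. The group $T_0^F$ acts by right multiplication.

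Let $\ell(\mathbf a)$ be the number of affine root hyperplanes separating $\mathbf a$ from $F\mathbf a$. It equals $\ell(x)$ for a $\sigma$-stable alcove. Put
$$\mu=F\mathbf a-\mathbf a,\qquad\Psi=\{\alpha\in\Phi\mid\alpha(\mu)<0<(F\alpha)(\mu)\}.$$

### 2.3. Main theorem

Let $\theta$ be a smooth character of $T_0^F$. A subscript $\theta$ denotes the isotypic part. The Lang isogeny attaches to $\theta$ a multiplicative rank one local system $\chi$ on $T_0$ with $F^*\chi\simeq\chi$.

The letter $E$ denotes a sufficiently large finite unramified extension of $K$. The trace function $\chi_E$ of $\chi$ on $T_0(E)$ is the composite of $\theta$ with the norm map, up to inversion according to one's conventions. Put $\chi_\alpha=(\alpha^\vee)^*\chi$ and
$$r_\alpha=\min\{r\geq0\mid\chi_\alpha\text{ is trivial on }1+\mathfrak p^{r+1}\}.$$
Then $r_\alpha=r_{-\alpha}=r_{F\alpha}$.

Let $N_\chi\subset N$ be the stabilizer of $\chi$. We call $\theta$ *regular* if $N_\chi=T$. In that case every $\chi_\alpha$ is nontrivial, since otherwise the reflection in $\alpha$ would fix $\chi$.

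**Theorem 2.3.1.** *Let $\theta$ be regular. There is a representation $\Pi_\theta$ of $J_x(K)$, compactly induced from an irreducible representation of a compact open subgroup, with the following properties.*

1. *Suppose that $\theta$ is trivial on $T_{m+}^F$ and that $|\alpha(\mu)|>2m$ for all $\alpha\in\Phi$. If $b$ is not $\sigma$-conjugate to $x$, then $H_c^*(\dot X^m_{x,\mathbf a}(b))_\theta=0$. Moreover,*
$$H^i_c(\dot X^m_{x,\mathbf a}(x))_\theta\simeq\begin{cases}\Pi_\theta&\text{if }i=\ell(\mathbf a)-\langle2\rho,\nu\rangle+\sum_{\alpha\in\Psi}(2m-r_\alpha),\\0&\text{otherwise.}\end{cases}$$
2. *Suppose that $T$ is elliptic in $J_x$, and let $\tilde\theta$ be a character of $T^F$ extending $\theta$. The largest quotient $\pi(\tilde\theta)$ of $\Pi_\theta$ on which the centre acts by $\tilde\theta$ is irreducible and supercuspidal.*

Note that $\Pi_\theta$ does not depend on $\mathbf a$ or $m$.

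## 3. Convolution on the loop group

In this section $\theta$ is arbitrary unless stated otherwise.

### 3.1. Admissible subgroups

For nonproportional roots, write the commutator formula as
$$[u_\alpha(a),u_\beta(c)]=\prod_{i,j\ge1}u_{i\alpha+j\beta}(C_{\alpha\beta ij}\,a^ic^j).$$
We call $f\colon\Phi\to\mathbb Z$ *quasi-concave* if $f(\alpha)+f(-\alpha)\geq0$ and
$$f(i\alpha+j\beta)\le if(\alpha)+jf(\beta)+\mathrm{ord}\,C_{\alpha\beta ij}$$
for every term of this formula. Let $U_f$ be the group generated by the $U_{\alpha,f(\alpha)}$, and put $A_f=T_0U_f$.

We use the following result of Bruhat and Tits [BT72, 6.4.9], which holds over $\breve K$ and over $E$. Let $U^\pm$ be the unipotent subgroups attached to any positive system. Then $U_f\cap U^\pm$ is the product, in any order, of the corresponding groups $U_{\alpha,f(\alpha)}$, and
$$U_f=(U_f\cap U^-)(U_f\cap U^+)(U_f\cap N).\tag{3.1}$$
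The last factor is generated by the analogous factors of the rank one subgroups.

**Definition 3.1.1.** A group $A=A_f$ is *admissible* if $f$ is quasi-concave and $f(\alpha)+f(-\alpha)>r_\alpha$ for all $\alpha$. We then write $f=f_A$.

**Lemma 3.1.2.** *An admissible group satisfies $A=(A\cap U^-)\,T_0\,(A\cap U^+)$. The pullback $\chi_A$ of $\chi$ under the projection to $T_0$ is multiplicative and independent of the positive system. Intersections of two admissible groups are admissible, and the $\chi_A$ are compatible with restriction.*

*Proof.* By (2.1) and (3.1), the group $U_f\cap N$ is generated by elements of the groups $\alpha^\vee(1+\mathfrak p^{r_\alpha+1})$. This gives the decomposition. Over $E$, it shows that $\chi_E$ is trivial on $U_f(E)\cap T$. So $\chi_E$ extends to a character of $A(E)$ that is trivial on the normal subgroup $U_f(E)$.

This character is the trace function of $\chi_A$. Since this holds for all large $E$, Chebotarev's theorem gives the assertions on $\chi_A$. Finally, uniqueness of coordinates in the big cell gives $A_f\cap A_{f'}=A_{\max(f,f')}$. ∎

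The next estimate is a form of [LNY26a, Lemma 3.1].

**Lemma 3.1.3.** *If $\gamma=i\alpha+j\beta$ occurs in the commutator formula, then*
$$r_\gamma\le\max(r_\alpha,r_\beta)+2\,\mathrm{ord}\,C_{\alpha\beta ij}.$$

*Proof.* Put $r=\max(r_\alpha,r_\beta)$. If $\gamma^\vee\in\mathbb Z\alpha^\vee+\mathbb Z\beta^\vee$, then $r_\gamma\le r$. Otherwise $\alpha,\beta$ are short and $\gamma$ is long in a subsystem of type $B_2$ or $G_2$. Put $d=2$ or $d=3$ accordingly. Then $C_{\alpha\beta ij}=\pm d$ and $d\gamma^\vee\in\mathbb Z\alpha^\vee+\mathbb Z\beta^\vee$.

We may assume that $e=\mathrm{ord}\,d$ is finite. For $n>e$, the $d$-th power map sends $1+\mathfrak p_E^n$ onto $1+\mathfrak p_E^{n+e}$. Taking $n=r+e+1$ proves the claim. ∎

For $y\in\mathcal A$ put
$$f_y(\alpha)=\lceil r_\alpha/2-\alpha(y)\rceil,\qquad J_y=A_{f_y}.$$
The function $f_y$ is quasi-concave by Lemma 3.1.3.

A *$\chi$-wall* is a hyperplane on which some $r_\alpha/2-\alpha$ takes a constant integer value. We call $y$ *generic* if $\alpha(y)\notin\frac12\mathbb Z$ for all $\alpha$. In that case $f_y(\alpha)+f_y(-\alpha)=r_\alpha+1$. So $J_y$ is admissible, and it lies in the Iwahori subgroup $G_{y,0}$.

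Let $d(y,y')$ be the number of $\chi$-walls separating two generic points. We have $FJ_y=J_{Fy}$, and $nJ_yn^{-1}=J_{ny}$ for $n\in N_\chi$.

### 3.2. Convolution and twisted traces

We measure bounded open subsets of the loop group by their relative dimension, normalized by $\dim A_f=-\sum_\alpha f(\alpha)$. This dimension is invariant under $F$ and under translation on both sides.

Let $\mathscr D$ be the category of bounded constructible complexes on $G$ satisfying three conditions:

- they have bounded support;
- they are pulled back from $G/Q$ for some congruence subgroup $Q=G_{\mathbf a,s}$ with $s>0$;
- they are equivariant under $(\mathsf T,\chi|_{\mathsf T})$ on both sides, in the sense of [LY20, §2].

For a complex that descends to $G/\mathsf TQ$, put
$$\int\mathcal F=R\Gamma_c(G/\mathsf TQ,\mathcal F)[-2\dim\mathsf TQ].$$
This is independent of $Q$, because shrinking $Q$ gives a fibration in affine spaces. Put $b'=bx^{-1}$. For $\mathcal F,\mathcal G\in\mathscr D$, define
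$$(\mathcal F*\mathcal G)(g)=\int_h\mathcal F(h)\otimes\mathcal G(h^{-1}g),\qquad O_b(\mathcal F)=\int_g\mathcal F(g^{-1}b'F(g)).$$
The second integrand descends because $F^*\chi\simeq\chi$. Its support is locally of finite type, and $O_b(\mathcal F)$ is a complex of smooth representations of $J_b(K)$.

**Lemma 3.2.1.** *We have $O_b(\mathcal F*\mathcal G)\simeq O_b(\mathcal G*F_*\mathcal F)$.*

*Proof.* The left side is the double integral of $\mathcal F(g^{-1}h)\otimes\mathcal G(h^{-1}b'F(g))$. Substitute $g'=b'F(g)$, which is an isomorphism of perfect ind-schemes. Since $F(g^{-1}h)=g'^{-1}b'F(h)$, integrating first over $g'$ gives the right side. All the maps used are $J_b(K)$-equivariant. ∎

For admissible $A$, let $e_A=\chi_A[2\dim A]$, extended by zero. Write $e_y=e_{J_y}$ for generic $y$.

The fibres of $A\times^{\mathsf T}A'\to AA'$ are affine spaces on which the local system is trivial. Hence $e_A*e_{A'}$ is a rank one local system on $AA'$, shifted by $[2\dim AA']$, where
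$$\dim AA'=-\sum_\alpha\min(f_A(\alpha),f_{A'}(\alpha)).$$
In particular, $e_A*e_{A'}\simeq e_{A'}*e_A\simeq e_A$ if $A'\subset A$.

Conversely, consider an $(A\times A',\chi_A\boxtimes\chi_{A'})$-equivariant complex supported on $AA'$. If its stalk at $1$ is one-dimensional, it is a shift of $e_A*e_{A'}$, because $A\cap A'$ is connected.

We will often use the following formula, obtained from $e_A*e_A\simeq e_A$:
$$(e_{A'}*e_A*e_{A''})_g\simeq R\Gamma_c(Z_g,\mathcal M)\,[2(\dim A'A+\dim AA''-\dim A)].\tag{3.2}$$
Here $Z_g=(A'A\cap gA''A)/A$, and $\mathcal M$ is the tensor product of the two rank one local systems.

**Lemma 3.2.2.**

1. *Let $A,B,A'$ be admissible. Suppose that, for some positive system, $f_B\geq f_A$ on the negative roots and $f_B\geq f_{A'}$ on the positive roots. Then $e_A*e_B*e_{A'}\simeq e_A*e_{A'}$.*
2. *If $d(y,y'')=d(y,y')+d(y',y'')$, then $e_y*e_{y'}*e_{y''}\simeq e_y*e_{y''}$.*

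*Proof.* In (1) we have $B=(B\cap A)(B\cap A')$. Thus $e_B\simeq e_{B\cap A}*e_{B\cap A'}$, and the two factors are absorbed by $e_A$ and $e_{A'}$.

In (2), each $f_{y'}(\alpha)$ lies between $f_y(\alpha)$ and $f_{y''}(\alpha)$. Apply (1) to a positive system for which $y''-y$ is dominant. ∎

For admissible $A$, put
$$X_A(b)=\{gA\mid g^{-1}b'F(g)\in A\cdot FA\},\qquad\ell(A)=\dim(A\cdot FA)-\dim A.$$
Let $\mathcal L$ be the local system on $X_A(b)$ induced by the one on $A\cdot FA$. Lemma 3.2.1, applied to $e_A*e_A$, gives
$$O_b(e_A)\simeq O_b(e_A*e_{FA})\simeq R\Gamma_c(X_A(b),\mathcal L)[2\ell(A)].\tag{3.3}$$
Note that $\ell(J_y)=d(y,Fy)$.

Suppose now that $\theta$ is trivial on $T^F_{m+}$, so that $r_\alpha\le m$. Then $A=T_0H$ is admissible, with $f_A(\alpha)=\lceil m-\alpha(\mathbf a)\rceil$ and $\ell(A)=\ell(\mathbf a)$.

The map $\dot X^m_{x,\mathbf a}(b)\to X_A(b)$ is a torsor under $(T_0/T_{m+})^F$. It is obtained from the Lang isogeny through the projection $H\,T_0\,FH\to T_0/T_{m+}$. Its $\theta$-part is $\mathcal L$, and this fixes our convention for $\chi$. Therefore
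$$R\Gamma_c(\dot X^m_{x,\mathbf a}(b))_\theta\simeq O_b(e_{T_0H})[-2\ell(\mathbf a)].\tag{3.4}$$

### 3.3. Crossing a wall

**Lemma 3.3.1.** *Suppose that $d(y,y')=1$, that the separating wall belongs to $\pm\alpha$, and that $\chi_\alpha$ is nontrivial. Then $e_y*e_{y'}*e_y\simeq e_y[2]$.*

*Proof.* Choose the sign of $\alpha$ so that $f_{y'}(\alpha)=f_y(\alpha)+1$. Then $f_y(\alpha)+f_{y'}(-\alpha)=r_\alpha$. For $a,c\in\mathbb A^1$ put
$$u(a)=u_\alpha([a]\varpi^{f_y(\alpha)}),\qquad v(c)=u_{-\alpha}([c]\varpi^{f_{y'}(-\alpha)}).$$
These elements represent the cosets of $J_y\cap J_{y'}$ in $J_y$ and in $J_{y'}$, respectively. By equivariance, it suffices to compute the stalks at the points $v(c)$.

By (2.1), the element $u(a)^{-1}v(c)$ lies in $J_{y'}J_y$ exactly when $1-[ac]\varpi^{r_\alpha}$ is a unit. This condition on $a$ defines $Z_{v(c)}\subset\mathbb A^1$, and $\mathcal M$ is the pullback of $\chi_\alpha$ by that unit.

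Let $c\neq0$. If $r_\alpha>0$, then $\mathcal M$ is a nontrivial Artin–Schreier sheaf on $\mathbb A^1$. If $r_\alpha=0$, it is a nontrivial Kummer sheaf on $\mathbb A^1\setminus\{c^{-1}\}$. In both cases the stalk vanishes. For $c=0$, formula (3.2) gives $R\Gamma_c(\mathbb A^1)[2\dim J_y+4]$, which is the stalk of $e_y[2]$. ∎

Put $\Delta_{y,y'}=e_y*e_{y'}[-d(y,y')]$.

**Proposition 3.3.2.** *Let $\theta$ be regular. Then $\Delta_{y,y'}*\Delta_{y',y''}\simeq\Delta_{y,y''}$ for all generic $y,y',y''$. The complex*
$$\mathcal R_b=O_b(\Delta_{y,Fy})\simeq R\Gamma_c(X_{J_y}(b),\mathcal L)[d(y,Fy)]$$
*is independent of the generic point $y$.*

*Proof.* By Lemma 3.2.2(2), the first formula holds when the distances add. Using a minimal gallery, we may therefore assume that $d(y',y'')=1$. If the distances do not add, then $\Delta_{y,y'}\simeq\Delta_{y,y''}*\Delta_{y'',y'}$, and Lemma 3.3.1 applies.

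Lemma 3.2.1 now gives
$$O_b(\Delta_{y,Fy})\simeq O_b(\Delta_{y,y'}*\Delta_{y',Fy})\simeq O_b(\Delta_{y',Fy}*\Delta_{Fy,Fy'})\simeq O_b(\Delta_{y',Fy'}).\qquad∎$$

### 3.4. Supports of equivariant complexes

Roche [Roc98] proved a result of the following kind under restrictions on $p$.

**Proposition 3.4.1.** *Let $y,y'$ be generic and $g\in G$. Suppose that $\chi_{J_y}$ and ${}^g\chi_{J_{y'}}$ are isomorphic on the identity component of $S=J_y\cap gJ_{y'}g^{-1}$. Then $g\in J_yN_\chi J_{y'}$. In particular, every $(J_y\times J_{y'},\chi_{J_y}\boxtimes\chi_{J_{y'}})$-equivariant complex is supported on $J_yN_\chi J_{y'}$.*

*Proof.* Moving $g$ in its double coset, we may assume that $g\in G(E)$ and that every component of $S$ has a rational point. The ratio of the two characters of $S(E)$ is trivial on the identity component. Replacing $E$ by its unramified extension of degree $n$ raises the values at the given points to the $n$-th power. So we may assume that the two characters agree on $S(E)$.

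Let $\mathcal H$ be the Hecke algebra of $G(E)$, and let $\epsilon_y$ be the idempotent attached to the character of $J_y(E)$. Then $\epsilon_y\delta_g\epsilon_{y'}\ne0$, where $\delta_g$ is the Dirac measure. Put $\mathcal H_{y,y'}=\epsilon_y\mathcal H\epsilon_{y'}$. Let $\mathcal N_{y,y'}$ be the span of the elements
$$\epsilon_y\delta_n\epsilon_{y'}=\epsilon_y\epsilon_{ny'}\delta_n\qquad(n\in N_\chi(E)).$$
It suffices to prove that $\mathcal H_{y,y'}=\mathcal N_{y,y'}$. Lemma 3.2.2 holds for the $\epsilon_y$, with the same proof.

*Step 1: Left multiplication by $\epsilon_{y_1}$ is a bijection $\mathcal H_{y,y'}\to\mathcal H_{y_1,y'}$ that maps $\mathcal N_{y,y'}$ onto $\mathcal N_{y_1,y'}$.*

We may assume that $d(y,y_1)=1$, with wall belonging to $\alpha$. Let $q_E$ be the order of the residue field of $E$. If $\chi_\alpha$ is nontrivial, the computation in Lemma 3.3.1 gives $\epsilon_y\epsilon_{y_1}\epsilon_y=q_E^{-1}\epsilon_y$.

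If $\chi_\alpha$ is trivial, the reflection in the wall has a representative $s\in N_\chi(E)$ in the rank one subgroup. Put $\eta=\epsilon_y\delta_s\epsilon_y$. The Bruhat decomposition in $\mathrm{SL}_2$ gives
$$\eta^2=\epsilon_y\epsilon_{y_1}\epsilon_y=q_E^{-1}\sum_c\epsilon_y\delta_{v(c)}\epsilon_y=q_E^{-1}\epsilon_y+(1-q_E^{-1})\eta.$$

In both cases $\epsilon_y\epsilon_{y_1}\epsilon_y$ is invertible in $\mathcal H_{y,y}$, and its inverse is a polynomial in it. By the symmetry between $y$ and $y_1$, it remains to prove that $\epsilon_{y_1}\mathcal N_{y,y'}\subset\mathcal N_{y_1,y'}$.

Put $y''=ny'$. If $y''$ lies on the same side of the wall as $y$, then $\epsilon_{y_1}\epsilon_y\epsilon_{y''}=\epsilon_{y_1}\epsilon_{y''}$. Otherwise this product equals $(\epsilon_{y_1}\epsilon_y\epsilon_{y_1})\epsilon_{y''}$. That is a linear combination of $\epsilon_{y_1}\epsilon_{y''}$ and, if $\chi_\alpha$ is trivial, of
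$$\epsilon_{y_1}\delta_s\epsilon_{y_1}\epsilon_{y''}=\delta_s\epsilon_y\epsilon_{y_1}\epsilon_{y''}=\delta_s\epsilon_y\epsilon_{y''}=\epsilon_{y_1}\delta_s\epsilon_{y''}.$$
This proves Step 1. The same assertion holds for right multiplication.

*Step 2: Coinvariants.*

Fix a Borel subgroup $TU$. Let $\overline{\mathcal H}$ be the eigenspace for $T_0(E)\times T_0(E)$, in the $U(E)\times U(E)$-coinvariants of $\mathcal H$, that receives the spaces $\mathcal H_{y,y'}$. The Bruhat decomposition gives a filtration of $\overline{\mathcal H}$. The graded piece for $w\in W$ has a basis indexed by the cosets $nT_0\subset N_\chi$ above $w$.

For such an $n$, the element $\delta_n\epsilon_{y'}$ lies in $\mathcal N_{ny',y'}$. Its support lies in $nU^-TU$, so it meets only the cells indexed by $w'\geq w$. Its image in the graded piece for $w$ is a nonzero multiple of the basis vector $nT_0$. Hence the images of all the spaces $\mathcal N$ span $\overline{\mathcal H}$.

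*Step 3: Conclusion.*

Let $\phi\in\mathcal H_{y,y'}$. By Step 2, there are finitely many $\phi_i\in\mathcal N_{y_i,y_i'}$ such that $\phi-\sum\phi_i$ has zero image in $\overline{\mathcal H}$. This difference is killed by averaging on both sides over a large compact subgroup of $U(E)$.

Take a generic point $y_*$ far out in the dominant direction. On $\phi$ and on the $\phi_i$, multiplication by $\epsilon_{y_*}$ on either side is the average over $(J_{y_*}\cap U)(E)$. Thus
$$\epsilon_{y_*}\phi\,\epsilon_{y_*}=\sum_i\epsilon_{y_*}\phi_i\,\epsilon_{y_*}\in\mathcal N_{y_*,y_*}.$$
Step 1 now gives $\phi\in\mathcal N_{y,y'}$. ∎

## 4. Proof of the main theorem

### 4.1. Removing the level subgroup

Let $\Phi^\pm=\{\alpha\mid\pm\alpha(\mu)>0\}$, and assume that no root vanishes on $\mu$. Consider the following condition on an admissible group $A$ and a generic point $y$:
$$f_A\geq f_y\geq f_{FA}\ \text{ on }\Phi^+,\qquad f_A\le f_y\le f_{FA}\ \text{ on }\Phi^-.\tag{4.1}$$
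Put $y'=F^{-1}y$ and $\Phi'^\pm=F^{-1}\Phi^\mp$. Then (4.1) implies that $f_{y'}\le f_A$ on $\Phi'^+$ and $f_{y'}\geq f_A$ on $\Phi'^-$. Note that $\Psi=\Phi^-\cap\Phi'^-$.

**Proposition 4.1.1.** *Assume (4.1).*

1. *For every $\theta$, we have $O_b(e_A)\simeq O_b(e_{y'}*e_A*e_y)$.*
2. *If $\theta$ is regular, then $e_{y'}*e_A*e_y\simeq e_{y'}*e_y[2\delta]$, where*
$$\delta=\sum_{\alpha\in\Psi}\big(\min(f_y(\alpha),f_{y'}(\alpha))-f_A(\alpha)\big).$$

*Proof.* By Lemma 3.2.2(1),
$$e_A*e_{FA}\simeq e_A*e_y*e_{FA}\simeq(e_A*e_y)*F_*(e_{y'}*e_A).$$
So (1) follows from (3.3) and Lemma 3.2.1.

For (2), Proposition 3.4.1 shows that the complex is supported on $J_{y'}TJ_y$. We compute its stalk at $t\in T$ by (3.2).

Let $U$ and $U'$ be the unipotent groups of $\Phi^+$ and $\Phi'^+$. Put $V=J_y\cap U$ and $V'=J_{y'}\cap U'$. Then $J_yA=VA$ and $J_{y'}A=V'A$. A point of $Z_t$ is therefore a coset $u'A=tuA$ with $u\in V$ and $u'\in V'$.

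Write $u'=u_1u_2$ with $u_1\in V'\cap U$ and $u_2\in V'\cap U^-$. Then
$$(u^{-1}t^{-1}u_1t)\cdot t^{-1}\cdot u_2\in A.$$
This is a decomposition in the big cell $UTU^-$, so all three factors lie in $A$. Hence $Z_t$ is empty unless $t\in T_0$, and the complex is supported on $J_{y'}J_y$.

For $t=1$ we get $u_2\in A$ and $u_1\in u(A\cap U)\subset V$. Thus $Z_1=(V\cap V')A/A$. This is an affine space of dimension $\sum_{-\Psi}(f_A-\max(f_y,f_{y'}))$, and $\mathcal M$ is trivial on it.

Evaluating the shift in (3.2) root by root, we find that the stalk at $1$ is
$$\overline{\mathbb Q}_\ell\Big[-2\sum_\Phi\min(f_{y'},f_A,f_y)\Big].$$
The stalk of $e_{y'}*e_y$ is given by the same formula without $f_A$. The two minima can differ only on $\Psi$, where $f_A$ is the smallest of the three values. This proves (2). ∎

**Corollary 4.1.2.** *Under the hypotheses of Theorem 2.3.1(1),*
$$R\Gamma_c(\dot X^m_{x,\mathbf a}(b))_\theta\simeq\mathcal R_b\Big[-\ell(\mathbf a)-\sum_{\alpha\in\Psi}(2m-r_\alpha)\Big].$$

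*Proof.* Take $A=T_0H$, and take $y$ generic and very close to $\mathbf a+\mu/2$. Since $|\alpha(\mu)|/2>m\geq m-r_\alpha/2\geq0$, condition (4.1) holds. Proposition 4.1.1 gives
$$O_b(e_A)\simeq\mathcal R_b[d(y',y)+2\delta].$$

Put $g=f_y-f_A$, $g'=f_{y'}-f_A$ and $c_\alpha=2m-r_\alpha$. Then $g'(\alpha)+g'(-\alpha)=-c_\alpha$ and $d(y',y)=\sum_{\Phi^-}|g-g'|$. On $\Phi^-\setminus\Psi$ we have $g\geq0\geq g'$. Therefore
$$d(y',y)+2\delta=\sum_\Psi(g+g')+\sum_{\Phi^-\setminus\Psi}(g-g')=\sum_{\Phi^-}g+\sum_{\Phi'^-}g'+\sum_{\Phi^-\setminus\Psi}c_\alpha.$$
Applying $F$ to the middle sum gives
$$\sum_{\Phi'^-}g'=\sum_{\Phi^+}(f_y-f_{FA})=\sum_{\Phi^-}(f_{FA}-f_y-c_\alpha).$$
Since $\sum_{\Phi^-}(f_{FA}-f_A)=\ell(\mathbf a)$, we obtain $d(y',y)+2\delta=\ell(\mathbf a)-\sum_\Psi c_\alpha$. The corollary follows from (3.4). ∎

### 4.2. Reduction to a variety of finite type

In this subsection $\theta$ is arbitrary. Choose $z\in\mathcal A$ with $Fz=z+\nu$. Moving $z$ along $\nu$, we may assume that $\alpha(z)\notin\frac12\mathbb Z$ whenever $\alpha(\nu)\ne0$.

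Put $\mathcal K=J_z$ and $\mathcal K_s=\mathcal K\cap G_{z,s}$. Let $y$ be generic and very close to $z$, so that $J_y\subset\mathcal K$. Reducing (3.1) modulo $G_{z,0+}$ gives two facts.

- For $s>0$, the group $\mathcal K_s$ is the product of $T_s$ and the groups $\mathcal K_s\cap U_\alpha$.
- The connected group $\mathcal K/\mathcal K_{0+}$ has the roots $\alpha$ with $r_\alpha=0$ and $\alpha(z)\in\mathbb Z$, and by dimension it has no others. This set is symmetric, so the group is reductive. The image of $J_y$ in it is a Borel subgroup.

Let $\mathcal K_M=\mathcal K\cap M$, which is the group $J_z$ formed in $M$. It is connected and $F$-stable, and $\mathcal K=\mathcal K_M\mathcal K_{0+}$. The next lemma is a variant of [GHKR10, Theorem 2.1.2].

**Lemma 4.2.1.** *Every element of $\mathcal K\cdot F\mathcal K$ has the form $k^{-1}F(k)$ with $k\in\mathcal K$.*

*Proof.* By Lang's theorem for $\mathcal K_M$, the element is $F$-conjugate under $\mathcal K$ to an element of $\mathcal K_{0+}\cdot F\mathcal K_{0+}$. We continue by successive approximation.

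For $s>0$, the set
$$Q_s=\mathcal K_{s+}\backslash(\mathcal K_s\cdot F\mathcal K_s)/F\mathcal K_{s+}$$
is a quotient of the abelian group $\mathcal K_s/\mathcal K_{s+}\times F\mathcal K_s/F\mathcal K_{s+}$. On it, $F$-conjugation by $k\in\mathcal K_s$ is translation by the class of $k^{-1}F(k)$. So it suffices to show that the homomorphism $\mathcal K_s\to Q_s$, $k\mapsto k^{-1}F(k)$, is surjective.

Let $R^\pm$ be the unipotent group with roots $\pm\alpha(\nu)>0$. Then $F$ maps $\mathcal K_s\cap R^-$ into itself and contracts it to $1$. The same holds for $F^{-1}$ and $\mathcal K_s\cap R^+$. Thus $Q_s$ is generated by the images of $\mathcal K_s\cap R^-$, $\mathcal K_s\cap M$ and $F(\mathcal K_s\cap R^+)$.

For $u$ in the first group, $k^{-1}=uF(u)F^2(u)\cdots$ solves $u=k^{-1}F(k)$. For $u$ in the third group, take $k=\cdots F^{-2}(u)F^{-1}(u)$. For the second group, use Lang's theorem. ∎

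Put $B=J_y\cap M$ and
$$Y=\{gB\in\mathcal K_M/B\mid g^{-1}F(g)\in B\cdot FB\}.$$
This variety is smooth of dimension $d=\dim(B\cdot FB)-\dim B$.

**Proposition 4.2.2.** *The variety $X_{J_y}(b)$ is empty unless $b$ is $\sigma$-conjugate to $x$. We have*
$$X_{J_y}(x)=\bigsqcup_{j\in G^F/\mathcal K_M^F}jY,\qquad d(y,Fy)=d+\langle2\rho,\nu\rangle.$$

*Proof.* Lemma 4.2.1 gives the first assertion. It also shows that $X_{J_y}(x)$ lies in the disjoint union of the $G^F$-translates of $\mathcal K/J_y$. We have $\mathcal K/J_y=\mathcal K_M/B$ and
$$J_yJ_{Fy}=(J_y\cap R^-)\,B\cdot FB\,(J_{Fy}\cap R^+).$$
This identifies the piece inside $\mathcal K/J_y$ with $Y$.

The last equality also gives $d(y,Fy)-d=\sum_{\alpha(\nu)>0}(f_y-f_{Fy})(\alpha)$. This sum is unchanged when $y$ is replaced by $Fy$. For sufficiently divisible $n$, the sums for $y,Fy,\dots,F^{n-1}y$ telescope to $n\langle2\rho,\nu\rangle$. ∎

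For the rest of Section 4, $\theta$ is regular. The study of $Y$ takes place inside $M$, and regularity is inherited by $M$. So in Propositions 4.3.1 and 4.4.1 we assume that $M=G$ and $Fz=z$.

### 4.3. Concentration in one degree

**Proposition 4.3.1.** *The natural map $H^*_c(Y,\mathcal L)\to H^*(Y,\mathcal L)$ is an isomorphism, and both sides vanish outside degree $d$.*

*Proof.* We work modulo a deep congruence subgroup, so that $\mathcal K$ is a linear algebraic group.

*Step 1: Cleanness.* Let $\mathcal F$ be the local system on $B\cdot FB$, extended by zero to $\mathcal K$. Its $*$-extension is equivariant, and $\mathcal K\cap T=T_0$. By Proposition 3.4.1, the two extensions agree. Since the Lang map is étale, the $!$- and $*$-extensions of $\mathcal L$ to $\mathcal K/B$ agree too. Call this sheaf $\mathcal P$.

Put $P=B\mathcal K_{0+}$. Then $\mathcal K/P$ is a flag variety, hence proper. So the first assertion will follow if $\pi_!\mathcal P\to\pi_*\mathcal P$ is an isomorphism, where $\pi\colon\mathcal K/B\to\mathcal K/P$ is the projection.

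*Step 2: A commutator computation.* Let $\Sigma$ be the set of roots with $r_\alpha>0$, $r_\alpha/2-\alpha(z)\in\mathbb Z$ and $\alpha(y-z)>0$. For $a,c\in\mathbb A^\Sigma$ put
$$u(a)=\prod_{\alpha\in\Sigma}u_\alpha([a_\alpha]\varpi^{f_z(\alpha)})\in B,\qquad v(c)=\prod_{\alpha\in\Sigma}u_{-\alpha}([c_\alpha]\varpi^{f_z(-\alpha)}).$$

Let $S\subset B(E)$ be generated by $\ker(\chi_E|_{T_{0+}(E)})$ and by the groups $U_{\alpha,n}(E)$ with $n+\alpha(z)>r_\alpha/2$. The character of $B(E)$ is trivial on $S$.

Consider root elements of $\mathcal K_{0+}(E)$, for nonproportional roots, whose depths at $z$ are $s$ and $s'$. Since $s,s'>0$, we have $is+js'>\max(s,s')$. By Lemma 3.1.3, their commutator lies in $S$. Commutators with $T_{0+}(E)$ also lie in $S$, and those for opposite roots are given by (2.1).

It follows that $S$ is normal in $\mathcal K_{0+}(E)$. In the quotient, $T_{0+}(E)$ is central, and two root elements commute unless they belong to $\alpha$ and $-\alpha$ with $\alpha\in\Sigma$. Consequently $v$ identifies $\mathbb A^\Sigma$ with $P/B$, and $v(c)^{-1}u(a)v(c)\in B$. By (2.1), the character of $B(E)$ takes on this element the value
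$$\prod_{\alpha\in\Sigma}\chi_E\big(\alpha^\vee(1+[a_\alpha c_\alpha]\varpi^{r_\alpha})\big).$$
Thus $\chi_B(v(c)^{-1}u(a)v(c))$ is an Artin–Schreier sheaf $\mathcal L_\psi(\sum\kappa_\alpha a_\alpha c_\alpha)$ with all $\kappa_\alpha\neq0$.

*Step 3: Fourier transform.* On $\mathcal K\times\mathbb A^\Sigma$, put
$$\mathcal G(h,c)=\mathcal F\big(v(c)^{-1}hF(v(c))\big).$$
After base change along $\mathcal K\to\mathcal K/P$, the map $\pi$ becomes the projection $\mathrm{pr}\colon\mathcal K\times\mathbb A^\Sigma\to\mathcal K$. The sheaf $\mathcal P$ becomes the pullback of $\mathcal G$ by the Lang map. By smooth base change, it suffices to show that $\mathrm{pr}_!\mathcal G\to\mathrm{pr}_*\mathcal G$ is an isomorphism.

We may check this after pulling back along the smooth surjection $(a,h)\mapsto u(a)h$. By Step 2 and the left equivariance of $\mathcal F$,
$$\mathcal G(u(a)h,c)\simeq\mathcal L_\psi\Big(\sum\kappa_\alpha a_\alpha c_\alpha\Big)\otimes\mathcal G(h,c).$$
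So the pulled-back map is the natural map from the $!$-Fourier transform of $\mathcal G$ over $\mathcal K$ to its $*$-Fourier transform. This map is an isomorphism for every constructible complex [Lau87, Théorème 1.3.1.1].

*Step 4: The degree.* Let $B^u$ be the unipotent radical of $B$. The variety
$$\tilde Y=\{gB^u\mid g^{-1}F(g)\in B^u\cdot FB^u\}$$
is a finite étale cover of $Y$. It is quasi-affine, because the quotient of a linear group by a unipotent subgroup is quasi-affine. Choose an open immersion $j$ of $\tilde Y$ into an affine variety of dimension $d$.

The map $H^i_c(\tilde Y,\mathcal L)\to H^i(\tilde Y,\mathcal L)$ factors through the cohomology of $j_!\mathcal L$. By Artin's vanishing theorem, it is zero for $i>d$. The corresponding map for $Y$ is a direct summand of it and is an isomorphism. Hence $H^i_c(Y,\mathcal L)=H^i(Y,\mathcal L)=0$ for $i>d$. The same holds for $\mathcal L^{-1}$, and Poincaré duality gives the vanishing for $i<d$. ∎

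Put $\tau=H^d_c(Y,\mathcal L)$. By duality, $H_c^d(Y,\mathcal L^{-1})\simeq\tau^\vee$.

### 4.4. Irreducibility

For $\gamma\in G^F$ put $\Omega=\mathcal K\gamma\mathcal K$. Let $I(\Omega)$ be the space of $\mathcal K^F$-maps from $\tau$ to the part of $\mathrm{cInd}_{\mathcal K^F}^{G^F}\tau$ indexed by $\Omega^F/\mathcal K^F$. Let $Z$ be the centre of $G$.

**Proposition 4.4.1.** *We have $\dim I(\mathcal K)=1$. If $T$ is elliptic, then $I(\Omega)=0$ unless $\Omega\subset Z^F\mathcal K$.*

*Proof.* Call the highest nonzero cohomology group of a complex its *leading term*; the zero complex has leading term $0$. By the Leray spectral sequence, the leading term of $R\Gamma_c$ is unchanged by pullback to a torsor under a connected algebraic group. All varieties below are taken modulo sufficiently deep congruence subgroups, whose choice does not affect leading terms.

Consider the pairs $(g,g')\in\mathcal K\times\Omega$ such that $k=g^{-1}F(g)$ and $k'=g'^{-1}F(g')$ lie in $B$. They form a torsor over $Y\times\Omega^FY$ under the connected group $(B\cap F^{-1}B)^2$. Setting $h=g^{-1}g'$ identifies their quotient by $\mathcal K^F$ with
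$$\mathcal S=\{(k,k',h)\in B\times B\times\Omega\mid F(h)=k^{-1}hk'\}.$$
Hence $I(\Omega)$ is the leading term of $R\Gamma_c(\mathcal S,\chi_B(k)^{-1}\otimes\chi_B(k'))$.

The fibre of $\mathcal S$ over $h$ is empty or a torsor under $B\cap hBh^{-1}$. A nontrivial multiplicative local system on a connected group has no cohomology. So, by Proposition 3.4.1, only the finitely many strata $h\in BtB$ with $t\in T$ contribute.

Pull back such a stratum along $(b_1,b_2)\mapsto h=b_1tb_2$. This map is a torsor under the connected group $B\cap tBt^{-1}$. The equation becomes
$$F(t)=F(b_1)^{-1}\cdot(k^{-1}b_1)\cdot t\cdot(b_2k')\cdot F(b_2)^{-1}.$$
The four variable factors range freely over $FB$, $B$, $B$ and $FB$. The coefficient sheaf is the tensor product of their four local systems.

Write $\delta_t$ for translation by $t$. The contribution of the stratum then has the same leading term as the stalk at $F(t)$ of
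$$e_{Fy}*e_y*\delta_t*e_y*e_{Fy}\simeq e_{Fy}*e_y*e_{ty}*e_{tFy}*\delta_t.$$
By Proposition 3.3.2, this is a shift of a rank one local system on $FB\cdot t\cdot FB$. So the stratum contributes only if $F(t)\in tT_0$, and then its leading term is one-dimensional.

For $\Omega=\mathcal K$, the only stratum is $B$. If $T$ is elliptic, the condition $F(t)\in tT_0$ forces $t\in Z^FT_0$. Both assertions follow. ∎

*Proof of Theorem 2.3.1.* We return to general $\nu$ and put
$$\Pi_\theta=\mathrm{cInd}_{\mathcal K_M^F}^{J_x(K)}\tau.$$
By Proposition 4.4.1, $\tau$ is nonzero and irreducible. By Propositions 3.3.2, 4.2.2 and 4.3.1, we have $\mathcal R_b=0$ unless $b$ is $\sigma$-conjugate to $x$, and $\mathcal R_x\simeq\Pi_\theta[\langle2\rho,\nu\rangle]$. Corollary 4.1.2 now gives (1).

For (2), let $Z$ be the centre of $M$. The group $Z^F\cap\mathcal K_M$ lies in $T_0^F$ and acts on $\tau$ by $\theta$. Hence
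$$\pi(\tilde\theta)=\mathrm{cInd}_{Z^F\mathcal K_M^F}^{M^F}(\tilde\theta\otimes\tau).$$
By Proposition 4.4.1, the inducing representation is intertwined only by the inducing subgroup. A representation compactly induced from such an irreducible representation is irreducible and supercuspidal, by the standard criterion [BH06, 11.4]. ∎

**Remark 4.4.2.** Let $T$ be elliptic in $G$, and take $y-z$ in the chamber of a convex Borel subgroup. Then $B^u$ is the group $\mathcal I_\phi^+$ of [LNY26b]. Section 4 of that paper identifies the induction of $\tau$ to $G^F_{z,0}$, up to sign, with Lusztig's deep level representation. Thus $\pi(\tilde\theta)$ is the supercuspidal representation constructed there, and Proposition 4.4.1 gives another proof of its irreducibility. For large $p$ it is a regular supercuspidal representation in the sense of Kaletha; see [Nie24].

## 5. Application to semi-infinite Deligne–Lusztig varieties

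### 5.1. Dimension at higher level

Let $h$ be the largest Coxeter number of a component of $\Phi$. Let $\mathrm{def}(x)$ be the $K$-rank of the quasi-split inner form of $G$ minus the $K$-rank of $J_x$.

We use He's dimension formula [He14, Theorem 12.1], [He18, Theorem 4.2]. It states that, for basic $b$ and $w$ in the shrunken Weyl chambers, a nonempty variety $X_w(b)$ of Iwahori level has dimension
$$\tfrac12\big(\ell(w)+\ell(\eta_\sigma(w))-\mathrm{def}(b)\big).$$
See [GHN15, §2] for the reduction to quasi-split groups. In our notation, $w$ is shrunken if all $|\alpha(\mu)|>1$. The length of $\eta_\sigma(w)$ is the distance between the Weyl chamber of $\mu$ and its image under $F$, which is $|\Psi|$.

**Proposition 5.1.1.** *Suppose that $\nu=0$ and that $|\alpha(\mu)|>4mh+1$ for all $\alpha$. Then*
$$\dim\dot X^m_{x,\mathbf a}(x)=\tfrac12\big(\ell(\mathbf a)+|\Psi|-\mathrm{def}(x)\big)+m|\Psi|.$$

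*Proof.* Take $\theta=1$, so that the $J_y$ are Iwahori subgroups. Fix a generic $y$ very close to $\mathbf a+\mu/2$. For an admissible group $A$ satisfying (4.1), put
$$V_A=\prod_{\alpha\in\Psi}(A\cap U_\alpha),\qquad D(A)=\dim X_A(x)-\ell(A)-\sum_\Psi f_A.$$
We claim that $V_A\subset V_{A'}$ implies $D(A)\le D(A')$.

By (3.3) and Proposition 4.1.1(1), the top degree of $O_x(e_{y'}*e_A*e_y)$ is $2(\dim X_A(x)-\ell(A))$. Up to shift, this complex is the cohomology of a scheme with constant coefficients. So its top degree is the maximum of the top degrees of the strata given by the double cosets $C=J_{y'}nJ_y$.

Counting the fibre dimension of the multiplication map shows that the stalks of $e_{y'}*e_A*e_y$ on $C$ have top degree
$$-2\dim C-2\,\mathrm{codim}(A\cap C,A).$$
In the notation of Proposition 4.1.1, we have a product decomposition
$$A=(A\cap U'\cap U^-)\cdot V_A\cdot T_0(A\cap U).$$
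The first factor lies in $J_{y'}$ and the last lies in $J_y$. Hence the codimension equals that of $V_A\cap C$ in $V_A$. Normalizing $\dim V_A=-\sum_\Psi f_A$, we get
$$D(A)=\max_C\big(c_C+\dim(V_A\cap C)\big),$$
with constants $c_C\in\mathbb Z\cup\{-\infty\}$ independent of $A$. This proves the claim.

Now put $\xi=m\sum_{\Phi^+}\alpha^\vee$ and
$$A_0=G_{\mathbf a,0},\qquad A=T_0H,\qquad A_1=G_{\mathbf a+\xi,0}.$$
Since $|\alpha(\xi)|\le2m(h-1)$ for all $\alpha$, these three groups satisfy (4.1). We have $V_{A_1}\subset V_A\subset V_{A_0}$, so $D(A_1)\le D(A)\le D(A_0)$.

The varieties $X_{A_0}(x)$ and $X_{A_1}(x)$ have Iwahori level, contain the base point, and are shrunken with the same $\Psi$. Moreover,
$$\ell(A_1)-\ell(A_0)=\sum_{\Phi^+}\alpha(F\xi-\xi)=2\sum_\Psi\alpha(\xi),\qquad\sum_\Psi(f_{A_1}-f_{A_0})=-\sum_\Psi\alpha(\xi).$$
He's formula therefore gives $D(A_1)=D(A_0)$, and so $D(A)=D(A_0)$. Since $f_A=f_{A_0}+m$, we obtain $\dim X_A(x)=\dim X_{A_0}(x)+m|\Psi|$. ∎

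### 5.2. Homology at infinite level

Let $T$ be an elliptic maximal torus of $G$ that splits over $\breve K$. Take $x=b=1$, so that $F=\sigma$. Let $TU$ be any Borel subgroup over $\breve K$.

Choose $\lambda\in X_*(T)$, strictly dominant for $U$, such that no root vanishes on $F\lambda-\lambda$. This is possible because $F-1$ is invertible on the span of the coroots. Let $\Psi_\lambda$ be the set $\Psi$ formed with $F\lambda-\lambda$ in place of $\mu$. For integers $r,m\geq0$ put
$$H^m_r=G_{\mathbf a+r\lambda,\,m+},\qquad\dot X^m_r=\dot X^m_{1,\mathbf a+r\lambda}(1)=\{gH_r^m\mid g^{-1}F(g)\in H^m_r\cdot FH^m_r\}.$$
By Subsection 2.2, these are affine Deligne–Lusztig varieties of level $m$ in the usual sense.

**Theorem 5.2.1.**

1. *For $g\in G$, we have $gU\in X^{(U)}$ if and only if, for every $m$, we have $gH^m_r\in\dot X^m_r$ for all large $r$. Likewise, $gU=g'U$ if and only if, for every $m$, we have $gH^m_r=g'H^m_r$ for all large $r$.*
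2. *Let $\theta$ be regular and trivial on $T^F_{m+}$. For all sufficiently large $r$,*
$$H_i(\dot X^m_r)_\theta\simeq\begin{cases}\Pi_\theta&\text{if }i=\sum_{\alpha\in\Psi_\lambda}(r_\alpha+1)-\mathrm{def}(1),\\0&\text{otherwise.}\end{cases}$$

*For each extension $\tilde\theta$ of $\theta$ to $T(K)$, the corresponding quotient $\pi(\tilde\theta)$ is an irreducible supercuspidal representation of $G(K)$. It is independent of $U$ and $\lambda$.*

*Proof.* By uniqueness of coordinates in the big cell, an element lies in $H^m_r$ for all large $r$ if and only if it lies in $T_{m+}U$. This gives the second assertion of (1).

Let $R^\pm$ be the maximal unipotent subgroups defined by $\pm(F\lambda-\lambda)$. Then $U\cap R^+\subset FU$ and $FU\cap R^-\subset U$. For large $r$, the same inclusions hold for $H_r^m$. Hence
$$U\cdot FU=(U\cap R^-)(FU\cap R^+),$$
$$H^m_r\cdot FH^m_r=(H^m_r\cap R^-)\,T_{m+}\,(FH^m_r\cap R^+).$$
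Comparing coordinates in the big cell $R^-TR^+$ gives the first assertion of (1).

For (2), the vector $\mu$ attached to $\mathbf a+r\lambda$ is $F\mathbf a-\mathbf a+r(F\lambda-\lambda)$. For large $r$, Theorem 2.3.1 and Proposition 5.1.1 therefore apply, with $\Psi=\Psi_\lambda$. Subtracting the cohomological degree from twice the dimension gives the stated value of $i$. ∎

### 5.3. Arbitrary characters

We return to a general $x$.

**Theorem 5.3.1.** *Let $\theta$ be any character of $T_0^F$ trivial on $T^F_{m+}$, and suppose that $|\alpha(\mu)|>2m$ for all $\alpha$. Consider*
$$\sum_i(-1)^i\,[H^i_c(\dot X^m_{x,\mathbf a}(b))_\theta]$$
*in the Grothendieck group of finitely generated smooth representations of $J_b(K)$. This class is zero unless $b$ is $\sigma$-conjugate to $x$. For $b=x$, it equals*
$$\sum_i(-1)^i\,[\mathrm{cInd}_{\mathcal K_M^F}^{J_x(K)}H^i_c(Y,\mathcal L)].$$
*In particular, it is independent of $\mathbf a$ and $m$. In the setting of Subsection 5.2, it is independent of $U$.*

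*Proof.* Let $y,y'$ be generic, and let $A$ be either $T_0H$ or a group $J_{y''}$ with $y''$ generic. We claim that
$$[e_y*e_A*e_{y'}]=[e_y*e_{y'}]\quad\text{in }K_0(\mathscr D).\tag{5.1}$$

By Proposition 3.4.1, both complexes are supported on finitely many double cosets $J_ynJ_{y'}$ with $n\in N_\chi$. Their stabilizers $J_y\cap J_{ny'}$ are connected. So the classes are determined by the Euler characteristics of the stalks at these points $n$.

The torus $\mathsf T$ acts on the variety $Z_n$ of (3.2) by left multiplication, and $\mathcal M$ is equivariant because $n$ fixes $\chi$. The Euler characteristic of an equivariant sheaf equals that of its restriction to the fixed locus. Indeed, on the complement, the fibres of the quotient map on each stratum are tori of positive dimension.

The centralizer of $\mathsf T$ in $J_y$ is $T_0$, so the only fixed point of $J_yA/A$ is the base point. It lies in $Z_n$ if and only if $n\in AJ_{y'}$. By the Iwahori–Bruhat decomposition, this means that $n\in T_0$. The shift in (3.2) is even, so (5.1) follows.

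By (5.1) and Lemma 3.2.1,
$$[O_b(e_y*e_{Fy})]=[O_b(e_y*e_{y'}*e_{Fy})]=[O_b(e_{y'}*e_{Fy}*e_{Fy'})]=[O_b(e_{y'}*e_{Fy'})].$$
Thus this class is independent of $y$. Taking $y$ near $\mathbf a+\mu/2$, we see from Proposition 4.1.1(1) and (5.1) that it equals $[O_b(e_{T_0H})]$. By (3.4), that is the alternating sum in the statement. Taking $y$ near $z$, we conclude by (3.3) and Proposition 4.2.2. ∎
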